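# Uniform Eulerian circuits in dimension two and Poisson ensembles of loops

Claude

*Autonomous unpublished manuscript*

**Abstract.** Replace each edge of the $N\times N$ discrete torus by two opposite arcs, and choose an Eulerian circuit uniformly at random. The circuit makes four excursions from the origin, and Aldous and Yu asked how long they are. We show that the lengths of the three shorter ones converge in law, without any normalization. The circuit converges locally to a single two-sided path which uses every arc of $\mathbb Z^2$. The main estimate comes from writing an exponential moment of the uniform spanning tree through the occupation field of a Poisson ensemble of loops. We also prove that a rotor walk on $\mathbb Z^2$ started from the uniform spanning tree directed to infinity is recurrent, for every rotor mechanism.

**Résumé.** Un circuit eulérien uniforme du tore discret bidirigé de dimension deux fait quatre excursions hors de l'origine. Nous montrons que les longueurs des trois plus courtes convergent en loi, sans normalisation, et que le circuit converge localement vers un unique chemin bi-infini parcourant tous les arcs de $\mathbb Z^2$.

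# 1. Introduction

## 1.1. Random Eulerian circuits: history

An Eulerian circuit of a directed graph is a closed path which uses every arc exactly once. By the BEST theorem [AB, TS], such a circuit is encoded by a spanning tree, which records the last exit from each vertex, and by an ordering of the other exits. A uniform circuit can therefore be sampled from a uniform spanning tree [KMUW]. Its geometry is hard to read from this encoding, because decoding requires running the whole path.

Aldous asked in 1996 what a uniform circuit looks like on the bidirected discrete torus. The problem is recorded by Aldous and Yu [AY], who single out the lengths of the excursions from a vertex. On $(\mathbb Z/N\mathbb Z)^2$ there are four of them,
$$L_1\ge L_2\ge L_3\ge L_4,\qquad L_1+L_2+L_3+L_4=4N^2 .$$
The scenario proposed in [AY] is that $L_2$ has a random polynomial size, with $\log L_2/\log N$ having a limit law of support $[0,2]$. We know of no earlier result showing even that $L_2=o(N^2)$ in probability.

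The decoding procedure is a rotor walk, a model introduced in [PDDK] and surveyed in [HLMPPW]. Angel and Holroyd [AH] constructed recurrent initial configurations for it. Chan studied rotor walks started from the wired spanning forest of a transient graph [C1, C2], and proved recurrence for a family of randomized planar walks with local memory [C3]. Halberstam and Hutchcroft [HH] used the BEST theorem and Wilson's algorithm to analyse one-sided infinite Eulerian paths, and proved a conjecture of Diaconis and Freedman.

Wilson's algorithm [W] produces a spanning tree together with a collection of erased loops. Le Jan [LJ] identified these loops with a Poisson ensemble of intensity one. Lupu [Lu] developed this duality for one-dimensional diffusions. He also studied generators with a creation of mass term, showed that conjugating by a positive function leaves the loop measure unchanged, and computed the exponential moments of occupation fields against signed potentials.

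## 1.2. Random Eulerian circuits: present work

We determine the size of the planar excursions. The polynomial scenario does not occur, since $L_2$ is tight.

Our main tool is the circle of ideas in [Lu, Sections 2.3, 3.8, 4.2 and 6.2], transposed to the lattice. Tilting the spanning tree by a gradient adds a drift to the underlying walk. A conjugation turns this drift into a signed potential. The cost of the tilt is then an exponential moment of the occupation field of the loops. We estimate it by separating the loops which visit the origin from the others.

Two further ingredients are borrowed. One is the identity of Holroyd and Propp [HP], which compares a rotor walk with a weight on its configuration. The other is the use of a slowly varying test function, familiar from arguments of Mermin–Wagner type [MS]. Here the test function is of order $\log\log|y|$.

Together they show that a rotor walk is unlikely to reach a distant wired boundary without returning to its starting point. We then rearrange two long excursions into such an escaping walk. This leaves open the possibility of excursions which are long but do not reach the boundary. We exclude them by finding an exact wired boundary inside the spanning tree of the torus.

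We do not expect our rates to be optimal. We do not treat the scaling limit of the circuit, nor rotor walks with independent initial rotors.

## 1.3. Results and layout

In Chapter 2 we recall the facts we need on stacks, spanning trees and Green's functions. In Chapter 3 we prove the exponential moment estimate (Proposition 3.4). In Chapter 4 we apply it to rotor walks and Eulerian circuits in a wired domain (Propositions 4.2 and 4.3).

Chapter 5 contains the main results. We show that, uniformly in $N$,
$$\mathbb P(L_2>\ell)\le C(\log \ell)^{-1/10}$$
(Proposition 5.4). In particular $\log L_2/\log N$ tends to $0$ in probability. We then show that $(L_2,L_3,L_4)$ converges in law, and that the circuit converges locally to a two-sided Eulerian path of $\mathbb Z^2$ (Proposition 5.5).

In Chapter 6 we prove recurrence of the rotor walk started from the uniform spanning tree of $\mathbb Z^2$ directed to infinity, for arbitrary cyclic orders at the vertices (Proposition 6.2).

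## 1.4. A list of frequently used notations

- $|y|$, $B_r$: the supremum norm, and the box $\{y\in\mathbb Z^2:|y|\le r\}$.
- $\nabla f(e)=f(z)-f(y)$, for an arc $e=(y,z)$.
- $\Delta f(y)=\sum_{z\sim y}(f(z)-f(y))$.
- $D$: a finite subset of $\mathbb Z^2$.
- $G_D$: the bidirected graph obtained by contracting $\mathbb Z^2\setminus D$ to a vertex $b$. Multiple edges are kept and loops at $b$ are removed.
- $\Delta_D$, $g$: the Laplacian on functions vanishing off $D$, and $g=(-\Delta_D)^{-1}$.
- $K=g(0,0)$.
- $A$: the potential kernel.
- $C$, $c$: positive absolute constants. The constants in $O(\cdot)$ are also absolute.

Sums over edges count each unoriented edge once.

# 2. Preliminaries on stacks, trees and Green's functions

## 2.1. Stacks and rotor walks

A *stack* at a vertex $y$ is a linear ordering $s_y(1),s_y(2),\dots$ of the arcs leaving $y$, from top to bottom. The *rotor walk* leaves its current vertex by the top arc, and moves this arc to the bottom of the stack.

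**Theorem (BEST).** *Let $o$ be a vertex of a finite connected directed graph in which in-degrees equal out-degrees. Given an Eulerian circuit started at $o$, list at each vertex the outgoing arcs in their order of use. This is a bijection onto the stack configurations whose bottom arcs, at the vertices other than $o$, form a spanning tree directed to $o$. The circuit is recovered by running the rotor walk from $o$.*

Let $\mathcal S_D$ be the set of stack configurations on $D$ whose bottom arcs $T(y)=s_y(4)$ form a spanning tree of $G_D$ directed to $b$. Let $\mathbb P_D$ be the uniform law on $\mathcal S_D$. Under $\mathbb P_D$, the tree $T$ is uniform. Given $T$, the three upper arcs are ordered uniformly, independently at different vertices.

The following is proved in [HLMPPW, Section 3].

**Property 2.1.** *Let $0\in D$ and $s\in\mathcal S_D$. The rotor walk started at $0$ reaches $b$. Let $\Phi(s)$ be the configuration at that time. Then $\Phi$ is a bijection of $\mathcal S_D$, which preserves the cyclic order of each stack.*

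We write $n(s)\geq 1$ for the number of visits of this walk to $0$, the initial one included.

## 2.2. Uniform spanning trees

We use Wilson's algorithm [W] and the following standard facts [Pe, BLPS, LP].

**Property 2.2.**

(i) *Give a weight $p(y,z)$ to each arc leaving a vertex of $D$. The sum of $\prod_{y\in D}p(T(y))$, over the spanning trees of $G_D$ directed to $b$, is the determinant of the operator $f\mapsto\sum_{z\sim y}p(y,z)(f(y)-f(z))$ on functions vanishing off $D$.*

(ii) *Contracting edges of a finite connected graph makes its uniform spanning tree stochastically smaller on the remaining edges. Passing to a connected subgraph makes it stochastically larger on the edges of that subgraph.*

(iii) *In a finite connected planar graph, the duals of the edges absent from a uniform spanning tree form a uniform spanning tree of the dual graph.*

(iv) *The free and wired uniform spanning trees of $B_R$ have the same local limit as $R\to\infty$. This limit, the uniform spanning tree of $\mathbb Z^2$, is a.s. connected and one-ended.*

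By (ii) and (iv), the uniform spanning tree of the torus has the same local limit.

## 2.3. Green's functions

Let $Y$ be simple random walk on $\mathbb Z^2$, and $\tau$ its exit time from $D$. The next facts are in [LL, Chapters 4 and 6], where the potential kernel is $4A$ and the Green's function is $4g$.

**Property 2.3.** *There is an even function $A\ge0$ on $\mathbb Z^2$ with $A(0)=0$ and $\Delta A=1_{\{0\}}$, equal to $1/4$ at the neighbors of $0$, with the following properties.*

(i) *$A(y)=\frac1{2\pi}\log(1+|y|)+O(1)$, and $|\nabla A(y,z)|\le\min\big(\frac14,\frac{C}{1+|y|}\big)$.*

(ii) *$g(y,x)=\mathbb E_y[A(Y_\tau-x)]-A(y-x)$ for $x,y\in D$.*

*Moreover (Beurling's estimate), given a path from $0$ to $\{|z|=M\}$, a walk started in $B_m$, $1\le m<M$, reaches $\{|z|=M\}$ before this path with probability at most $C(m/M)^{1/2}$.*

**Lemma 2.4.** *Let $D\supseteq B_{2r}$ and $x,y,z\in B_{r+1}$, with $z\sim y$. Then*
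$$g(y,x)=K-A(y-x)+O(1),\tag{2.1}$$
$$g(y,x)-g(z,x)=A(z-x)-A(y-x)+O(1/r).\tag{2.2}$$

*Proof.* The function $q(y,x)=g(y,x)+A(y-x)$ is symmetric and equals $\mathbb E_y[A(Y_\tau-x)]$. For $x\in B_{r+1}$ we have $|Y_\tau-x|\ge r$. So $q$ changes by $O(1/r)$ when $x$ moves to a neighbor in $B_{r+1}$. By symmetry the same holds for $y$, which gives (2.2). Since $q(0,0)=K$, (2.1) follows. ∎

# 3. Exponential moments of the spanning tree

## 3.1. A slowly varying function

In this chapter and the next one, $r$ is large and $D\supseteq B_{2r}$. All the estimates are uniform in $D$. Set
$$a:=\min_{|y|\ge r}A(y),\qquad h:=\log\big(1+\min(A,a)\big),\qquad H:=\log(1+a).$$
Then $h(0)=0$, and $h(y)=H$ for $|y|\ge r$. Moreover $H=\log\log r+O(1)$. By Property 2.3 (ii), $K\ge a\ge c\log r$. We also set
$$\alpha(y):=\frac{1_{y\in B_r}}{(1+|y|)\log(2+|y|)},$$
and note that $\sum_y\alpha(y)^2\le C$.

**Lemma 3.1.**

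(i) *$\Delta h\le0$ off the origin, $\Delta h(0)\le1$, $\sum_y\Delta h(y)=0$ and $\sum_y|\Delta h(y)|\le2$.*

(ii) *$|\nabla h(y,z)|\le C\alpha(y)$.*

(iii) *We have*
$$\sum_yA\,\Delta h=-H,\qquad \Big|\sum_yA^2\Delta h\Big|\le C\log r,\qquad \sum_y\sum_{z\sim y}\nabla h(y,z)^2A(y)\le2H .$$

*Proof.* (i) The function $h$ is a concave function of $A$, and $A$ is harmonic off $0$. This gives the first claim. The second follows from $h\le A$. The third holds because $h-H$ has finite support, and the fourth follows from the first three.

(ii) On an edge $\{y,z\}$, the gradients of $h$ and $A$ have the same sign, and
$$|\nabla h|\le\frac{|\nabla A|}{1+\min(A(y),A(z))}.\tag{3.1}$$
Also $\nabla h(y,z)=0$ if $|y|>r$. We conclude with Property 2.3 (i).

(iii) Summing by parts,
$$\sum_{\rm edges}\nabla h\,\nabla A=-\sum_yA\,\Delta h=-\sum_y(h-H)\Delta A=H .$$
Since $|\nabla A|\le1/4$, (3.1) gives $|\nabla h|\,(A(y)+A(z))\le2|\nabla A|$. Hence
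$$\sum_{\rm edges}(\nabla h)^2(A(y)+A(z))\le2\sum_{\rm edges}\nabla h\,\nabla A=2H,$$
which is the last claim. Finally,
$$\Big|\sum_yA^2\Delta h\Big|=\sum_{\rm edges}\nabla h\,\nabla A\,(A(y)+A(z))\le2\sum_{\text{edges of }B_r}(\nabla A)^2\le C\log r .\qquad∎$$

## 3.2. Conjugation and the occupation field

Let $\mathcal L_D$ be the Poisson ensemble of loops of intensity one associated to the generator $\Delta_D$, and $\widehat{\mathcal L}_D$ its occupation field. We write $\langle\cdot,\cdot\rangle$ for the scalar product given by the counting measure.

**Property 3.2** ([LJ]). *The loops of $\mathcal L_D$ which avoid $0$ form a copy of $\mathcal L_{D\setminus\{0\}}$, independent of the other loops. The field $\widehat{\mathcal L}_D$ has the law of $\frac12(\phi_1^2+\phi_2^2)$, where $\phi_1,\phi_2$ are independent centered Gaussian fields of covariance $g$. In particular $\mathbb E[\widehat{\mathcal L}_D(y)]=g(y,y)$, and*
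$$\mathbb E\big[e^{-\langle V,\widehat{\mathcal L}_D\rangle}\big]=\frac{\det(-\Delta_D)}{\det(-\Delta_D+V)}$$
*for every real potential $V$ such that $-\Delta_D+V$ is positive definite.*

The statistic we need to control is
$$S:=\sum_{y\in D}\nabla h(T(y)).$$
Given $t\in\mathbb R$, set $u:=e^{th}$ and $V:=\Delta u/u$. The potential $V$ is supported in $B_r$, and may take both signs.

**Proposition 3.3.** *The operator $-\Delta_D+V$ is positive definite, and*
$$\mathbb E_D\big[e^{tS}\big]=\frac{\det(-\Delta_D+V)}{\det(-\Delta_D)}=\mathbb E\big[e^{-\langle V,\widehat{\mathcal L}_D\rangle}\big]^{-1}.$$

*Proof.* For $f$ vanishing off $D$ and $y\in D$,
$$\frac1{u(y)}\big((-\Delta_D+V)(uf)\big)(y)=\sum_{z\sim y}\frac{u(z)}{u(y)}\big(f(y)-f(z)\big).\tag{3.2}$$
Multiplying by $u(y)^2f(y)$ and summing, we get
$$\langle uf,(-\Delta_D+V)(uf)\rangle=\sum_{\text{edges }\{y,z\}}u(y)u(z)\big(f(y)-f(z)\big)^2.\tag{3.3}$$
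This proves positivity. By (3.2), $-\Delta_D+V$ is conjugate to the operator of Property 2.2 (i) with weights $e^{t\nabla h}$. The two operators have the same determinant, which gives the first equality. The second one is Property 3.2. ∎

## 3.3. The loops through the origin and the other loops

**Proposition 3.4.** *For $|t|\le1/4$, we have $\mathbb E_D[e^{tS}]\le Ce^{2t^2H}$.*

*Proof.* Let $D'=D\setminus\{0\}$ and $g_V=(-\Delta_D+V)^{-1}$. By Proposition 3.3 and Cramer's rule,
$$\mathbb E_D\big[e^{tS}\big]=\frac{\det(-\Delta_{D'}+V)}{\det(-\Delta_{D'})}\times\frac{K}{g_V(0,0)}.\tag{3.4}$$
The first factor is the contribution of the loops avoiding $0$, and the second is that of the loops visiting $0$.

*Loops avoiding the origin.* Let $g'$ be the Green's function of $D'$, extended by zero. By Property 3.2 and Jensen's inequality, the first factor is
$$\mathbb E\big[e^{-\langle V,\widehat{\mathcal L}_{D'}\rangle}\big]^{-1}\le\exp\Big(\sum_yV(y)g'(y,y)\Big).$$
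For $y\in B_r$ we have $A(y)\le CK$, so (2.1) gives
$$g'(y,y)=g(y,y)-\frac{g(0,y)^2}{K}=2A(y)-\frac{A(y)^2}{K}+O(1).$$
By Lemma 3.1 (ii),
$$V(y)=\sum_{z\sim y}\big(e^{t\nabla h(y,z)}-1\big)=t\Delta h(y)+\frac{t^2}2\sum_{z\sim y}\nabla h(y,z)^2+O(\alpha(y)^3).$$
We sum these three terms against $g'(y,y)$.

- By Lemma 3.1 (i) and (iii), and since $K\ge c\log r$, the first gives $-2tH+O(1)$.
- Since $g'(y,y)\le2A(y)+C$, Lemma 3.1 (ii) and (iii) bound the second by $2t^2H+C$.
- The third gives $O(1)$, because $\sum_y\alpha(y)^3\log(2+|y|)\le C$.

So the first factor in (3.4) is at most $Ce^{-2tH+2t^2H}$.

*Loops visiting the origin.* The number $1/g_V(0,0)$ is the minimum of $\langle F,(-\Delta_D+V)F\rangle$ over the functions $F$ on $D$ with $F(0)=1$. Take $F=u\,g(\cdot,0)/K$. By (3.3),
$$\frac K{g_V(0,0)}\le\frac1K\sum_{\text{edges }\{y,z\}}u(y)u(z)\big(g(y,0)-g(z,0)\big)^2 .$$
On an edge not contained in $B_r$, we have $u(y)u(z)=e^{2tH}$. The total energy of $g(\cdot,0)$ is $K$, so these edges contribute at most $Ke^{2tH}$ to the sum. By (2.2), the edges of $B_r$ contribute at most
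$$C\sum_{y\in B_r}\frac{(\log(2+|y|))^{2t}}{(1+|y|)^2}\le C(\log r)^{1+2t}\le CKe^{2tH}.$$
Here we used $2t\ge-1/2$. So the second factor in (3.4) is at most $Ce^{2tH}$.

The terms linear in $t$ cancel in the product, and the result follows. ∎

# 4. Eulerian circuits in a wired domain

## 4.1. Escape of the rotor walk

For $s\in\mathcal S_D$, define
$$W_y(s):=\frac14\sum_{i=1}^4i\,\nabla h(s_y(i)),\qquad W(s):=\sum_{y\in D}W_y(s).$$
The next lemma is the identity of Holroyd and Propp [HP], applied to the function $h$.

**Lemma 4.1.** *For every $s\in\mathcal S_D$, we have $W(\Phi(s))-W(s)\ge H-n(s)/4$.*

*Proof.* Moving the top arc $e$ at $y$ to the bottom changes $W$ by $\nabla h(e)-\frac14\Delta h(y)$. Let $m(y)$ be the number of exits from $y$ before the walk reaches $b$. The gradients along the walk add up to $H$. Hence
$$W(\Phi(s))-W(s)=H-\frac14\sum_ym(y)\Delta h(y).$$
We conclude by Lemma 3.1 (i), since $m(0)=n(s)$. ∎

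**Proposition 4.2.** *We have $\mathbb P_D(n=1)\le C(\log r)^{-1/8}$.*

*Proof.* Given $T$, each of the three upper arcs at $y$ has mean position $2$. So
$$\mathbb E_D[W_y\mid T]=\tfrac12\nabla h(T(y))+\tfrac12\Delta h(y).$$
Since $\sum_y\Delta h(y)=0$, we can write $W=\frac12S+Z$. Given $T$, the variable $Z$ is a sum over $y$ of independent centered terms, bounded by $C\alpha(y)$. Hoeffding's lemma gives $\mathbb E_D[e^{\pm Z/2}\mid T]\le C$. By Proposition 3.4 with $t=\pm1/4$,
$$\mathbb E_D\big[e^{\pm W/2}\big]\le Ce^{H/8}.$$
If $n(s)=1$, Lemma 4.1 shows that $W(\Phi(s))\ge\frac H2-\frac18$ or $W(s)\le-\frac H2+\frac18$. By Property 2.1, $\Phi$ preserves $\mathbb P_D$. Markov's inequality therefore bounds the probability of each event by $Ce^{H/8-H/4}$. This is at most $C(\log r)^{-1/8}$. ∎

## 4.2. Rearranging two excursions

**Proposition 4.3.** *Consider a uniform Eulerian circuit of $G_D$ started at $0$. Its first excursion from $0$ visits $b$ with probability at most $\frac14+C(\log r)^{-1/8}$.*

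*Proof.* View the circuit as a cyclic sequence, and cut it into excursions from $b$. Let $J\in\{1,2,3,4\}$ be the number of those which visit $0$. Then $J$ is also the number of excursions from $0$ which visit $b$. The first excursion from $0$ is uniform among the four. So the probability in question equals
$$\tfrac14\mathbb E[J]\le\tfrac14+\tfrac34\,\mathbb P(J\ge2).$$
By Proposition 4.2, it is enough to show that
$$\mathbb P(J\ge2)\le3\,\mathbb P_D(n=1).\tag{4.1}$$

Call *decomposition* a partition of the arcs of $G_D$ into excursions from $b$. Every decomposition comes from the same number of circuits, so our decomposition is uniform. Fix an order on the arcs leaving $b$, and list the excursions of a decomposition according to their first arcs. By the BEST theorem with $o=b$, there are exactly $\#\mathcal S_D$ decompositions.

Take a decomposition with $J\ge2$. Let $\omega$ be the first excursion in the list which visits $0$, and let $j$ be its number of visits to $0$. Since $J\ge2$, we have $j\in\{1,2,3\}$. Cut $\omega$ at its last visit to $0$, into an initial part $\omega^-$ and a final part $\omega^+$. Form a new list by putting $\omega^+$ in front, and leaving $\omega^-$ in the place of $\omega$. Let $s_y$ record the order in which the arcs leaving $y\in D$ appear in the new list.

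We claim that $s\in\mathcal S_D$. Let $e$ be the last arc leaving $y$ in the new list, and suppose that its endpoint $z$ is not $b$. If $e$ is not the final arc of $\omega^-$, then the next arc leaves $z$. If it is, then $z=0$, and a later excursion leaves $0$ because $J\ge2$. In both cases the last exit from $z$ comes after $e$. So the bottom arcs contain no cycle, which proves the claim.

The rotor walk from $0$ in the configuration $s$ follows $\omega^+$. Hence $n(s)=1$.

Finally, the pair $(s,j)$ determines the decomposition. Indeed, first run the rotor walk from $0$ to recover $\omega^+$. Then, with the stacks thus updated, run it successively from each arc leaving $b$, in the fixed order. Stop each run at $b$, except the first run which reaches $0$, which is stopped at its $j$-th arrival at $0$. This recovers $\omega^-$ and all the other excursions.

Thus our map is at most three-to-one, and (4.1) follows. ∎

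# 5. Eulerian circuits on the torus

## 5.1. A wired boundary inside the spanning tree

In this chapter we transfer Proposition 4.3 to the torus. We first show that the spanning tree surrounds the origin by a boundary inside which it is exactly a wired spanning tree.

**Lemma 5.1.** *Let $m\ge2$, $M\ge m^7$ and $D\supseteq B_M$. With probability at least*
$$1-C\Big(\frac{\log m}{\log M}+m^{-1/2}\Big),$$
*the vertices of $B_m$ are connected to one another, without passing through $b$, in the uniform spanning tree of $G_D$.*

*Proof.* Run Wilson's algorithm with root $0$. Start the first walk at a point $x$ with $|x|=m^6$. By optional stopping applied to $A$, it leaves $B_M$ before hitting $0$ with probability at most $C\log m/\log M$. Otherwise, its loop-erasure is a path from $x$ to $0$ which avoids $b$.

Next start the walks from the points of $B_m$. By Beurling's estimate, each of them reaches $\{|z|=m^6\}$ before this path with probability at most $Cm^{-5/2}$. There are at most $Cm^2$ such walks. ∎

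Let $R$ be large and $N\ge4R$. We identify $B_R$ with a subset of the torus, and set
$$r:=\big\lfloor e^{(\log R)^{4/5}}\big\rfloor,\qquad\rho:=\big\lfloor e^{(\log R)^{9/10}}\big\rfloor .$$
Let $\mathcal T$ be the unoriented uniform spanning tree of the torus. A *fence* is a simple cycle in $B_R$ which has $B_{2r}$ strictly inside it, and all of whose edges but one belong to $\mathcal T$.

**Lemma 5.2.** *A fence exists with probability at least $1-C(\log R)^{-1/10}$.*

*Proof.* Consider the following two events.

- $F_1$: the vertices of $B_\rho$ are connected to one another by edges of $\mathcal T$ lying in $B_R$.
- $F_2$: the unit squares having a corner in $B_{2r}$ are connected to one another by dual paths which stay in $[-\rho,\rho]^2$ and cross no edge of $\mathcal T$.

The event $F_1$ is increasing. By Property 2.2 (ii), its probability is at least the corresponding probability for the wired tree of $B_R$.

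The event $F_2$ is decreasing. Its probability is at least the corresponding probability for the free tree of $B_\rho$. By Property 2.2 (iii), the dual of that tree is a wired tree on the box of unit squares.

Apply Lemma 5.1 with $(m,M)=(\rho,R)$, and on the dual lattice with $(m,M)=(2r+1,\rho-1)$. We get
$$\mathbb P(F_1\cap F_2)\ge1-C(\log R)^{-1/10}.$$

Assume that both events hold. Let $\beta$ be the cycle bounding $[-\rho,\rho]^2$. By $F_1$, each edge $e$ of $\beta$ which is not in $\mathcal T$ forms with $\mathcal T$ a simple cycle $\gamma_e$ contained in $B_R$. The sum modulo $2$ of these cycles is $\beta$, since the difference is an even subgraph of a tree. Hence some $\gamma_e$ surrounds the square $[0,1]^2$.

The dual paths in $F_2$ cross neither $\mathcal T$ nor $e$. So all the squares with a corner in $B_{2r}$ are inside $\gamma_e$, and $\gamma_e$ is a fence. ∎

**Lemma 5.3.** *If a fence exists, there is an outermost one, denoted $\Gamma$. Let $D$ be the set of vertices strictly inside $\Gamma$. Conditional on $\Gamma$, the edges of $\mathcal T$ meeting $D$ form a uniform spanning tree of $G_D$.*

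*Proof.* Let $\gamma\neq\gamma'$ be two fences. Their intersection is the intersection of two paths of $\mathcal T$, so it is connected or empty. Hence $\gamma'\setminus\gamma$ is connected, and lies either inside or outside $\gamma$. Both cycles surround the origin, so their interiors are nested. This shows that $\Gamma$ is well defined.

It also shows that $\Gamma=\gamma$ if and only if $\gamma$ is a fence and every other fence uses an edge strictly inside $\gamma$. This event is determined by the edges which are not strictly inside $\gamma$.

Condition on the states of those edges, with $\Gamma=\gamma$. The ones which belong to $\mathcal T$ form a tree spanning the complement of $D$. Its completions to a spanning tree of the torus are exactly the spanning trees of $G_D$, and they are equally likely. ∎

## 5.2. Lengths of the excursions

**Proposition 5.4.** *Let $L_1\ge L_2\ge L_3\ge L_4$ be the lengths of the excursions from the origin of a uniform Eulerian circuit of the bidirected torus $(\mathbb Z/N\mathbb Z)^2$. For all $N\ge3$ and $\ell\ge2$,*
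$$\mathbb P(L_2>\ell)\le C(\log\ell)^{-1/10}.$$

*Proof.* Since $L_2\le2N^2$, we may assume that $\ell\le2N^2$. We may also assume that $\ell$ is large. Take $R=\lfloor\sqrt\ell/8\rfloor$, so that $N\ge4R$.

Start the circuit at $0$, along a uniformly chosen arc. By the BEST theorem, its stacks are sampled as follows. Direct $\mathcal T$ to $0$, put its arcs at the bottom of the stacks, and order all the other arcs uniformly and independently.

Suppose that a fence exists, and condition on $\Gamma$. Contracting the subtree spanned by the complement of $D$ does not change the first arc of the path from a vertex of $D\setminus\{0\}$ to $0$. By Lemma 5.3, the stacks on $D$ therefore have the same law as for a uniform Eulerian circuit of $G_D$ started at $0$.

These stacks decide whether the walk leaves $D$ before returning to $0$. Since $B_{2r}\subseteq D\subseteq B_R$, Proposition 4.3 and Lemma 5.2 give
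$$\mathbb P(\text{the first excursion leaves }B_R)\le\frac14+C(\log r)^{-1/8}+C(\log R)^{-1/10}\le\frac14+C(\log R)^{-1/10}.$$

Let $J_R$ be the number of excursions which leave $B_R$. The left-hand side above is $\frac14\mathbb E[J_R]$. The circuit covers the torus, so $J_R\ge1$. Hence
$$\mathbb P(J_R\ge2)\le\mathbb E[J_R]-1\le C(\log R)^{-1/10}.$$
If $J_R=1$, three excursions stay in $B_R$, and then $L_2\le4(2R+1)^2\le\ell$. ∎

## 5.3. The local limit

Let $(X^N_k)_{k\in\mathbb Z}$ be the uniform circuit started at $0$, extended periodically and lifted to $\mathbb Z^2$.

**Proposition 5.5.** *As $N\to\infty$, the process $X^N$ converges in finite-dimensional distributions to a process $(X_k)_{k\in\mathbb Z}$ with stationary increments. Moreover:*

(i) *The process $(X_k)_{k\ge0}$ is the rotor walk from $0$ whose bottom arcs off the origin are given by the uniform spanning tree of $\mathbb Z^2$ directed to $0$, all the other arcs being ordered uniformly and independently.*

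(ii) *Almost surely, $X$ uses every arc of $\mathbb Z^2$ exactly once.*

(iii) *Let $\lambda_2\ge\lambda_3\ge\lambda_4$ be the gaps between the four visits of $X$ to $0$. Then $(L_2,L_3,L_4)$ converges in law to $(\lambda_2,\lambda_3,\lambda_4)$.*

(iv) *We have $\mathbb E[\lambda_2^{1/2}]=+\infty$.*

*Proof.* The tree $\mathcal T$ converges locally to a connected tree, in which the path from any vertex to $0$ is finite. So its orientation towards $0$ converges too. The first $k$ steps of the walk depend only on the stacks in $B_k$. This gives the convergence for nonnegative times, and (i).

Shifting time by one step and translating back to the origin is a bijection of the set of circuits started at $0$. So $X^N$ has stationary increments, and the two-sided convergence follows.

The limit uses no arc twice. By Proposition 5.4, with probability at least $1-C(\log\ell)^{-1/10}$, the process $X^N$ visits $0$ four times during $[-3\ell,3\ell]$, for all large $N$. Hence $X$ visits $0$ four times a.s. By stationarity, it visits each vertex of its range four times, and so uses all the arcs leaving it. The range is therefore the whole of $\mathbb Z^2$, which proves (ii).

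On the event above, and for $N$ large, $(L_2,L_3,L_4)$ are the gaps between these four visits. This proves (iii).

For (iv), let $\sigma=\lambda_2+\lambda_3+\lambda_4$. The set $\{X_0,\dots,X_m\}$ has at least $m/4$ elements, so at least $c\sqrt m$ of them have a neighbor outside it. By (ii), such a vertex $X_k$ is also visited at some time outside $[0,m-1]$. Its first and last visits are thus at least $\min(k,m-k)$ apart. By stationarity,
$$c\sqrt m\le2\sum_{k=0}^m\mathbb P(\sigma\ge k).$$
If $\mathbb E[\sigma^{1/2}]$ were finite, the right-hand side would be $o(\sqrt m)$. Since $\sigma\le3\lambda_2$, (iv) follows. ∎

# 6. Rotor walks with a prescribed mechanism

## 6.1. A variance estimate

We now fix an arbitrary cyclic order of the four arcs leaving each vertex of $\mathbb Z^2$. A stack is then determined by its bottom arc. Let $\mathbb Q_D$ be the uniform law on the configurations of $\mathcal S_D$ having these cyclic orders. Under $\mathbb Q_D$ the tree $T$ is uniform, and $\Phi$ preserves $\mathbb Q_D$ by Property 2.1.

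The weight $W$ is no longer a gradient statistic of the tree on average. We therefore replace Proposition 3.4 by a second moment bound.

**Lemma 6.1.** *Let $r$ be large and $D\supseteq B_{2r}$. Then $\mathbb Q_D(n\le H)\le C/H$.*

*Proof.* We have $W=\sum_yw(T(y))$, where $|w(y,z)|\le C\alpha(y)$. Each arc takes each position once among the four rotations of a stack. Hence $\sum_{z\sim y}w(y,z)=\frac52\Delta h(y)$.

Apply Property 2.2 (i), keeping a single arc at one vertex, or at each of two vertices. For $y\ne y'$, this gives
$$\mathbb Q_D\big(T(y)=(y,z)\big)=g(y,y)-g(z,y),$$
$$\operatorname{Cov}\big(1_{T(y)=(y,z)},1_{T(y')=(y',z')}\big)=-\big(g(y,y')-g(z,y')\big)\big(g(y',y)-g(z',y)\big).$$
By (2.2), for $y,y'\in B_r$, the first quantity is $\frac14+O(1/r)$ and the second is $O\big((1+|y-y'|)^{-2}\big)$. Since $\sum_y\Delta h(y)=0$ and $\sum_y\alpha(y)\le Cr$, the mean of $W$ is $O(1)$. Moreover,
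$$\operatorname{Var}(W)\le C\sum_y\alpha(y)\sum_{|y'|\le|y|}\frac{\alpha(y')}{(1+|y-y'|)^2}.$$

Fix $y\in B_r$. For $|y|/2\le|y'|\le|y|$ we have $\alpha(y')\le C\alpha(y)$, so these terms contribute at most $C\alpha(y)\log(2+|y|)$ to the inner sum. The terms with $|y'|<|y|/2$ contribute at most $C/(1+|y|)$, which is of the same order. Therefore
$$\operatorname{Var}(W)\le C\sum_y\alpha(y)^2\log(2+|y|)\le CH .$$

If $n(s)\le H$, Lemma 4.1 shows that $|W(s)|$ or $|W(\Phi(s))|$ is at least $3H/8$. We conclude by Chebyshev's inequality. ∎

## 6.2. Recurrence

**Proposition 6.2.** *Fix any cyclic orders on $\mathbb Z^2$. Take as bottom arcs those of the uniform spanning tree of $\mathbb Z^2$, directed to infinity. Then, almost surely, the rotor walk started at $0$ visits every vertex infinitely often.*

*Proof.* A rotor walk which visits a vertex infinitely often does the same for its neighbors. So the walk leaves every box, and it is enough to show that it visits $0$ infinitely often.

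Lemmas 5.2 and 5.3 involve only the edges of $B_R$. Letting $N\to\infty$, they hold for the uniform spanning tree of $\mathbb Z^2$. Inside the fence $\Gamma$, the orientation to infinity is the orientation towards $\Gamma$. Conditional on $\Gamma$, the stacks on $D$ thus have law $\mathbb Q_D$.

Fix $k$, and take $R$ so large that $H\ge k$. By Lemma 6.1, the probability that the walk visits $0$ at most $k$ times is at most
$$C(\log R)^{-1/10}+C/H .$$
This tends to $0$ as $R\to\infty$. ∎

# Bibliography

[AB] T. van Aardenne-Ehrenfest and N. G. de Bruijn, Circuits and trees in oriented linear graphs, *Simon Stevin* 28 (1951).

[AH] O. Angel and A. E. Holroyd, Recurrent rotor-router configurations, *J. Comb.* 3 (2012).

[AY] D. Aldous and J. Yu, Random Eulerian circuits, *Open Problems in Mathematics* 2 (2014).

[BLPS] I. Benjamini, R. Lyons, Y. Peres and O. Schramm, Uniform spanning forests, *Ann. Probab.* 29 (2001).

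[C1] S. H. Chan, Rotor walks on transient graphs and the wired spanning forest, *SIAM J. Discrete Math.* 33 (2019).

[C2] S. H. Chan, Infinite-step stationarity of rotor walk and the wired spanning forest, *Proc. Amer. Math. Soc.* 149 (2021).

[C3] S. H. Chan, Recurrence of horizontal-vertical walks, *Ann. Inst. Henri Poincaré Probab. Stat.* 59 (2023).

[HH] N. Halberstam and T. Hutchcroft, Proof of the Diaconis–Freedman conjecture on partially-exchangeable processes, arXiv:2405.20276.

[HLMPPW] A. E. Holroyd, L. Levine, K. Mészáros, Y. Peres, J. Propp and D. B. Wilson, Chip-firing and rotor-routing on directed graphs, in *In and Out of Equilibrium 2*, Birkhäuser, 2008.

[HP] A. E. Holroyd and J. Propp, Rotor walks and Markov chains, *Contemp. Math.* 520 (2010).

[KMUW] D. Kandel, Y. Matias, R. Unger and P. Winkler, Shuffling biological sequences, *Discrete Appl. Math.* 71 (1996).

[LJ] Y. Le Jan, *Markov Paths, Loops and Fields*, Lecture Notes in Math. 2026, Springer, 2011.

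[LL] G. F. Lawler and V. Limic, *Random Walk: A Modern Introduction*, Cambridge University Press, 2010.

[LP] R. Lyons and Y. Peres, *Probability on Trees and Networks*, Cambridge University Press, 2016.

[Lu] T. Lupu, Poisson ensembles of loops of one-dimensional diffusions, arXiv:1302.3773.

[MS] O. A. McBryan and T. Spencer, On the decay of correlations in SO(n)-symmetric ferromagnets, *Comm. Math. Phys.* 53 (1977).

[PDDK] V. B. Priezzhev, D. Dhar, A. Dhar and S. Krishnamurthy, Eulerian walkers as a model of self-organized criticality, *Phys. Rev. Lett.* 77 (1996).

[Pe] R. Pemantle, Choosing a spanning tree for the integer lattice uniformly, *Ann. Probab.* 19 (1991).

[TS] W. T. Tutte and C. A. B. Smith, On unicursal paths in a network of degree 4, *Amer. Math. Monthly* 48 (1941).

[W] D. B. Wilson, Generating random spanning trees more quickly than the cover time, *Proc. 28th ACM Symposium on Theory of Computing*, 1996.
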